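\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[all]{xy}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{cons}[theo]{Construction}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\h}{\widehat}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\pgt}{\widehat{\mathrm{GT}}_p}
\newcommand{\GL}{\mathrm{GL}_1}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fz}{\mathfrak z}
\newcommand{\tn}{\tau_{\le n}}

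\title{Stable automorphisms of the little disks operads at a prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the homotopy automorphisms of the $p$-complete stable little $2$-disks operad form the group $\ZZ_p^\times\times(\ZZ_p\rtimes\pgt)$. For the chain operad over a separably closed field $k$ of characteristic $p$, they form the group $k^\times\times\pgt$. Both results follow from a comparison, valid for every $n$, between stable and unstable maps out of the little $n$-disks operad.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the automorphisms of the little $n$-disks operad $E_n$ after linearization over a ring of residue characteristic $p$. Operads have one color, $E_n(0)$ is a point, and mapping spaces are derived. For an operad in spaces $Q$ and an $E_\infty$-ring $R$, we write $R[Q]$ for the operad in $R$-modules $R\wedge\Sigma^\infty_+Q$. When $R$ is an ordinary ring, this is the operad of chains on $Q$. We write $\h Q$ for the pro-$p$ completion of $Q$, $\pgt$ for the pro-$p$ Grothendieck-Teichm\"uller group, and $\chi:\pgt\to\ZZ_p^\times$ for the cyclotomic character. Our point of departure is the following result.

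\begin{theo}[Horel, \cite{Hor}]\label{horel}
There is an isomorphism $\pi_0\Aut(\h E_2)\cong\pgt$, under which $\chi$ gives the action on $\pi_1\h E_2(2)=\ZZ_p$.
\end{theo}

Horel deduces that $\pgt$ is the automorphism group of the \emph{Hopf} cooperad of cochains on $E_2$ over an algebraically closed field of characteristic $p$. Without the Hopf structure, he proves that $\pgt$ acts faithfully on the $p$-complete stable operad $L_p\Sigma^\infty_+E_2$, and he conjectures that it accounts for all the automorphisms \cite[\S8.4]{Hor}. In characteristic zero, the problem with Hopf structure was solved by Fresse \cite{Fre} and the problem without it by Willwacher \cite{Wil}.

We solve the problem without Hopf structure, and with no assumption on the field. Call an $E_\infty$-ring $R$ \emph{complete local} if it is connective, $\pi_0R$ is a complete Noetherian local ring, and each $\pi_jR$ is finitely generated over $\pi_0R$. Throughout, the residue field $\kappa$ has characteristic $p$, $k$ is a separable closure of $\kappa$, and $G=\mathrm{Gal}(k/\kappa)$. Examples are all fields of characteristic $p$, the rings $\ZZ/p^m$ and $\ZZ_p$, and the $p$-complete sphere $\mathbb S_p$. Homomorphisms out of $G$ are understood to be continuous.

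\begin{theo}\label{main2}
Let $R$ be complete local. There is an equivalence of grouplike monoids $\Aut(R[E_2])\simeq\GL(R)\times\Aut_1(R[E_2])$, where
\[
\pi_i\Aut_1(R[E_2])\cong
\begin{cases}
\Hom(G,\ZZ_p)\rtimes_\chi\pgt& i=0,\\
\ZZ_p& i=1,\\
0& i\ge2.
\end{cases}
\]
In particular, $\pi_0\Aut(C_*(E_2;k))\cong k^\times\times\pgt$.
\end{theo}

The subscript $1$ refers to maps that are the identity in arity zero. For the sphere we obtain the answer to Horel's question.

\begin{coro}\label{sphere}
In operads in $p$-complete spectra, there is an isomorphism
\[\pi_0\Aut(L_p\Sigma^\infty_+E_2)\cong\ZZ_p^\times\times(\ZZ_p\rtimes_\chi\pgt).\]
\end{coro}

The conjecture therefore needs exactly two corrections. The factor $\ZZ_p^\times$ consists of rescalings, which act on every linear operad. The factor $\ZZ_p$ comes from the Galois group of $\FF_p$, and it disappears when the residue field is separably closed. It is analogous to the free loop space that appears in Mandell's theorem over $\FF_p$ \cite{Man}.

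These results are special cases of a comparison theorem that holds in all dimensions. A space is \emph{of finite type} if it is equivalent to a CW-complex with finite skeleta. For a space $T$, we set $\Map(BG,T)=\colim_N\Map(B(G/N),T)$, where $N$ runs over the open normal subgroups.

\begin{theo}\label{main}
Let $n\ge1$ and let $R$ be complete local. Let $Q$ be a simplicial operad with $Q(0)=Q(1)=*$ whose spaces are of finite type. Then $\Map(\h E_n,\h Q)$ is the limit of a natural tower $\{Z_s\}$ of $p$-finite spaces, and
\[\tn\Map_1(R[E_n],R[Q])\simeq\lim_s\Map(BG,\tn Z_s).\]
If $\Map(\h E_n,\h Q)$ is $n$-truncated, then so is $\Map_1(R[E_n],R[Q])$.
\end{theo}

The right hand side is $\tn\Map(\h E_n,\h Q)$ when $\kappa$ is separably closed, and its free loop space when $\kappa$ is finite. The range is optimal (Remark \ref{sharp}). The theorem applies to $Q=E_m$ through the Fulton-MacPherson model, and has the following consequence.

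\begin{theo}\label{mainn}
For every $n\ge1$ and every complete local $R$,
\[\pi_0\Aut(R[E_n])\cong(\pi_0R)^\times\times\big(\Hom(G,\pi_1\Aut(\h E_n))\rtimes\pi_0\Aut(\h E_n)\big).\]
\end{theo}

The proof starts with the high homotopy groups and works downwards. The $(n+1)$-fold loop space of $\Map(E_n,Q)$ is a space of maps of infinitesimal bimodules. This is a theorem of Ducoulombier and Turchin \cite{DT}, which extends work of Dwyer-Hess, Turchin and Boavida de Brito-Weiss; see \cite{HH} for its linear counterpart. We express this loop space as a cosifted limit, and such limits of $p$-finite spaces commute with mod $p$ chains. This determines the homotopy groups of the linear mapping space above degree $n$. The remaining groups are reached by a descending induction on cobar constructions, whose algebraic input is the integral logarithm of Oliver and Taylor \cite{Oli}.

\section{Pro-$p$ spaces and linearization}

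We fix $n\ge1$ and write $Z(Q)=\Map(E_n,Q)$ for an operad in spaces $Q$. The functor $Z$ preserves limits. We call $Q$ \emph{reduced} if $Q(0)$ and $Q(1)$ are contractible, and \emph{strictly reduced} if it is a simplicial operad in which both are a point.

\subsection{Pro-$p$ spaces}

A space is \emph{$p$-finite} if it is truncated, has finitely many components, and its homotopy groups are finite $p$-groups. Such spaces are of finite type and are closed under finite limits and retracts. A pro-$p$ space is a pro-object in $p$-finite spaces, and its materialization is its limit in spaces. Let $C^*$ denote continuous $\FF_p$-cochains. We use three standard facts.
\begin{enumerate}
\item[(P1)] The functor $C^*$ takes limits of pro-$p$ spaces to colimits of $E_\infty$-algebras. For pullbacks of $p$-finite spaces, this is the convergence of the Eilenberg-Moore spectral sequence \cite{Dwy}, \cite[\S1.1]{DAG}. The general case follows formally.
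\item[(P2)] A map of pro-$p$ spaces is an equivalence as soon as it induces an equivalence either on $C^*$ or on materializations \cite[\S3]{DAG}.
\item[(P3)] For $X$ of finite type, the truncated Bousfield-Kan tower $\{\tau_{\le s}\Tot_s\FF_p^{\bullet+1}X\}_s$ is the pro-$p$ completion of $X$ \cite[III.6]{BK}, \cite[Proposition 2]{Mor}.
\end{enumerate}

\subsection{Linearization}

For an $E_\infty$-ring $R$, let $RX$ be the fiber of $\Omega^\infty R[X]\to\Omega^\infty R$ over $1$. The functor $X\mapsto RX$ is lax symmetric monoidal, preserves the point, and receives a monoidal transformation from the identity. It therefore acts on reduced operads. If $R$ is a connective $\FF_p$-algebra and $X$ is of finite type, then
\begin{equation}\label{dual}
\Omega^\infty R[X]\simeq\Map_{\FF_p\text{-mod}}(C^*X,R).
\end{equation}

For $Q$ reduced, let $\Map_1(R[E_n],R[Q])$ be the fiber over $1$ of the restriction to arity zero $\Map(R[E_n],R[Q])\to\Omega^\infty R$. We define $\Aut_1$ in the same way.

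\begin{lemm}\label{linear}
For $Q$ reduced, there are natural equivalences
\[\Map_1(R[E_n],R[Q])\simeq Z(RQ),\qquad \Aut(R[E_n])\simeq\GL(R)\times\Aut_1(R[E_n]).\]
The second is an equivalence of monoids.
\end{lemm}

\begin{proof}
By adjunction, $\Map(R[E_n],R[Q])\simeq Z(\Omega^\infty R[Q])$. The space $Z(RQ)$ is the fiber of the map from this space to $Z(\Omega^\infty R[*])$, which is the space of $E_n$-algebra structures on the $R$-module $R$. An algebra whose unit map is invertible is initial. Hence the fiber of $Z(\Omega^\infty R[*])\to\Omega^\infty R$ over $1$ is contractible, which gives the first equivalence.

The group $\GL(R)$ acts on $R[*]$, the endomorphism operad of $R$, with $\lambda$ acting by $\lambda^{1-r}$ in arity $r$. Since $R[*]$ is the unit for the aritywise tensor product, we obtain a map of monoids $\GL(R)\times\Aut_1\to\Aut$. It lies over $\GL(R)$ and is an equivalence on fibers.
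\end{proof}

\subsection{Totalizations}

We shall often use two elementary observations. If $T$ is $n$-truncated, the fibers of $\tn X\to T$ are the $n$-truncations of the fibers of $X\to T$. The limit of a tower of $n$-connected spaces is $n$-connected if the groups $\pi_{n+1}$ satisfy the Mittag-Leffler condition. In particular, maps with $n$-connected fibers are closed under composition of towers.

\begin{lemm}\label{tot}
Let $X^\bullet$ be a cosimplicial space with $n$-connected terms, and let $M_q=\pi_{n+1+q}X^\bullet$.
\begin{enumerate}
\item If $X^\bullet$ is pointed and $H^a(M_q)=0$ for $a>q\ge1$, then $\tn\Tot X^\bullet$ is naturally an infinite loop space with $\pi_i=H^{n+1-i}(M_0)$ for $0\le i\le n$.
\item If $H^a(M_q)=0$ for all $a>0$ and $q\ge0$, then $\Tot X^\bullet$ is $n$-connected and $\pi_{n+1+q}\Tot X^\bullet=H^0(M_q)$.
\end{enumerate}
\end{lemm}

\begin{proof}
The terms are simply connected, so $\Tot\tau_{\le n+1+q}X^\bullet\to\Tot\tau_{\le n+q}X^\bullet$ is a principal fibration. Its classifying space is $\Tot K(M_q,n+2+q)$, whose $i$-th homotopy group is $H^{n+2+q-i}(M_q)$. In case (1), this space is $(n+1)$-connected for $q\ge1$. Hence $\Tot X^\bullet\to\Tot K(M_0,n+1)$ has $n$-connected fibers. In case (2), the classifying space is $K(H^0(M_q),n+2+q)$ for all $q\geq 0$.
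\end{proof}

\section{Nilpotent operads}

In this section we approximate an operad by operads built from finitely many principal fibrations. All operads are strictly reduced and indexed by finite sets. Inserting the nullary operation gives restriction maps $Q(S)\to Q(T)$ for $T\subset S$.

A \emph{$d$-truncated operad} $P$ consists of simplicial sets $P(S)$ for $|S|\le d$, with those partial compositions that stay in this range. Truncation has a right adjoint, the coskeleton (compare \cite[Chapter II.8]{Fre}), given by
\[cP(S)=\lim_{T\subset S,\ |T|\le d}P(T).\]
For $x\in cP(S)$, $y\in cP(S')$ and $a\in S$, the $T$-component of $x\circ_ay$ is $x_T$ if $T\cap S'=\varnothing$, and $x_{(T\setminus S')\cup\{a\}}\circ_ay_{T\cap S'}$ otherwise.

We call $P$ \emph{fibrant} if the maps $P(S)\to\lim_{T\subsetneq S}P(T)$ are Kan fibrations. In that case, the limit defining $cP$ is a homotopy limit. An operad in Kan complexes has a functorial fibrant replacement, namely the Bousfield-Kan homotopy limit $S\mapsto\operatorname{holim}_{T\subset S}Q(T)$, with composition given by the same formula.

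\begin{cons}
Let $d\ge2$, let $P$ be a fibrant $d$-truncated operad, and put $M=\lim_{T\subsetneq\{1,\dots,d\}}P(T)$. Consider a $\Sigma_d$-equivariant factorization $P(d)\to Y\to M$ whose second map is a fibration. Replacing $P(d)$ by $Y$ gives a fibrant truncated operad $P_Y$: compositions into arity $d$ pass through $P(d)$, and restrictions out of arity $d$ pass through $M$. The functor $Y\mapsto cP_Y$ preserves weak equivalences, so it is defined on the $\infty$-category of factorizations of $P(d)\to M$ in spaces with $\Sigma_d$-action.

Take $P=*$, and let $Y=X$ be a simplicial $\FF_p[\Sigma_d]$-module whose underlying space is $p$-finite. We denote the resulting operad by $K_d(X)$. Thus $K_d(X)(S)$ is a product of copies of $X$ indexed by the $d$-element subsets of $S$.
\end{cons}

\begin{defi}
An \emph{Eilenberg-MacLane operad} is a finite product of operads $K_d(X)$. The class of \emph{nilpotent} operads is the smallest class that contains $*$ and is closed under equivalences, retracts, and homotopy fibers of maps to Eilenberg-MacLane operads.
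\end{defi}

An Eilenberg-MacLane operad $K$ is pointed by $0$. It is the loop object of another such operad $BK$, obtained by delooping the modules $X$. If $Q$ is nilpotent, then so is $Q\times K$, the fiber of the zero map $Q\to BK$. The spaces of a nilpotent operad are $p$-finite.

\begin{prop}\label{nilpotent}
If $P$ is a fibrant $d$-truncated operad whose spaces are $p$-finite, then $cP$ is nilpotent.
\end{prop}

\begin{proof}
We induct on $d$. For $d=1$ we have $cP=*$. For $d\ge2$, factor $P(d)\to M$ equivariantly as an injection $P(d)\to Y_0$ followed by a trivial fibration. Then $cP_{Y_0}\simeq cP_M$ is the coskeleton of the $(d-1)$-truncation of $P$, so it is nilpotent.

Given $Y_i\supset P(d)$, put $X_i=\tau_{\le i}(\FF_p[Y_i]/\FF_p[P(d)])$. Let $Y_{i+1}$ be the pullback of the path fibration of $X_i$ along $Y_i\to X_i$. Constant paths embed $P(d)$ in $Y_{i+1}$. The map $Y_i\to X_i$ vanishes on $P(d)$, so it defines a map of operads $cP_{Y_i}\to K_d(X_i)$, whose homotopy fiber is $cP_{Y_{i+1}}$. Hence all the $Y_i$ are $p$-finite and all the $cP_{Y_i}$ are nilpotent.

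For $q\le i$, every class in $H^q(Y_i,P(d);\FF_p)$ is pulled back from the pair $(X_i,0)$. It therefore vanishes on $(Y_{i+1},P(d))$. By (P2), the map $P(d)\to\{Y_i\}$ is an equivalence of pro-$p$ spaces.

Let $\rho_i$ be the space of retractions of $Y_i$ onto $P(d)$ over $M$. As $P(d)$ and $M$ are $p$-finite, the $\rho_i$ are uniformly truncated and their colimit is contractible. Since $B\Sigma_d$ is of finite type, $\colim\rho_i^{h\Sigma_d}$ is contractible too. So for some $i$ the factorization $P(d)$ is a retract of the factorization $Y_i$, and $cP$ is a retract of $cP_{Y_i}$.
\end{proof}

\begin{coro}\label{tower}
Let $Q$ be strictly reduced with spaces of finite type. There is a natural tower of nilpotent operads $\{Q_s\}$ under $Q$ which is the pro-$p$ completion in each arity. For every connective $\FF_p$-algebra $R$, we have
\[\Map(\h E_n,\h Q)\simeq\lim_sZ(Q_s),\qquad Z(RQ)\simeq\lim_sZ(RQ_s).\]
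\end{coro}

\begin{proof}
The functors in (P3) are lax symmetric monoidal and preserve the point. Apply the $s$-th one to $Q$, replace fibrantly, truncate at arity $s$ and apply $c$. The result $Q_s$ is nilpotent by Proposition \ref{nilpotent}. The first formula follows from the adjunction between completion and materialization \cite[\S5]{Hor}, and the second from \eqref{dual}.
\end{proof}

\section{Homotopy groups above degree $n$}

\subsection{Delooping}

We need the theorem of \cite{DT} in a multiplicative form. We derive this form from the theory of centralizers, following ideas of Lurie \cite[\S5.3.2]{HA} and Francis \cite{Fra}. Let $f:A\to B$ be a map of $E_n$-algebras in a presentably symmetric monoidal $\infty$-category $\mathcal C$. We use two results.
\begin{enumerate}
\item[(D1)] There is a terminal $E_n$-space $\fz(f)$ equipped with an $E_n$-map $\fz(f)\otimes A\to B$ under $A$. This map identifies $\fz(f)$ with the space of maps $A\to B$ of operadic $A$-modules. This is \cite[Theorem 5.3.1.30]{HA}, after taking maps from the unit into the centralizer.
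\item[(D2)] There is a fully faithful monoidal functor $\fB$ from $E_n$-algebras in $\mathcal C$ to $\mathcal C$-enriched $(\infty,n)$-categories under the unit $\mathbf 1$. It is natural in $\mathcal C$, and it is the $n$-fold delooping on grouplike $E_n$-spaces \cite[\S6.3]{GH}.
\end{enumerate}
Let $X$ be a pointed $(n-1)$-connected space. Then
\[\Map_{E_n}(\Omega^nX,\fz(f))\simeq\Map_{\fB A/}(X\otimes\fB A,\fB B)\simeq\Map_*(X,\Map(\fB A,\fB B)).\]
So the group of units $\fz(f)^\times$ is $\Omega_f^n\Map(\fB A,\fB B)$ as an $E_n$-space. Moreover, $\Map_{E_n}(A,B)$ is the fiber of $\Map(\fB A,\fB B)\to\Map(\mathbf 1,\fB B)$. We obtain a natural fiber sequence of $E_n$-spaces
\begin{equation}\label{adjoint}
\Omega^n_f\Map_{E_n}(A,B)\to\fz(f)^\times\to\Map_{\mathcal C}(1,B)^\times.
\end{equation}

For an operad $Q$, consider the $\infty$-category of right $Q$-modules with the Day convolution product. The module $Q$ has endomorphism operad $Q$, so a point $z\in Z(Q)$ makes it an $E_n$-algebra $A_z$. From now on, $A$ denotes $A_{\mathrm{id}}$, an algebra in right $E_n$-modules. Induction $z_!$ is symmetric monoidal, is left adjoint to restriction $z^*$, and sends $A$ to $A_z$. We put
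\[H(Q,z)=\fz(A\to z^*A_z)\simeq\fz(\mathrm{id}_{A_z}).\]

\begin{prop}\label{deloop}
For $Q$ reduced, there is an equivalence of $E_n$-spaces $\Omega_z^{n+1}Z(Q)\simeq H(Q,z)$, natural in $(Q,z)$.
\end{prop}

\begin{proof}
The space $Z(Q)$ is the space of $E_n$-algebra structures on the module $Q$. The space of endomorphisms of this module is $Q(1)\simeq*$. Hence
\[\Omega_zZ(Q)\simeq\Map_{E_n}(A_z,A_z)\simeq\Map_{E_n}(A,z^*A_z).\]
Since $\Map(1,z^*A_z)=Q(0)\simeq*$, the sequence \eqref{adjoint} gives $\Omega^{n+1}_zZ(Q)\simeq H(Q,z)^\times$.

It remains to see that $H=H(Q,z)$ is grouplike. Acting twice on $A_z$ gives, by (D1), a unital $E_n$-map $H\times H\to H$, which is the composition of $A_z$-module maps. By the Eckmann-Hilton argument it agrees with the product on $\pi_0H$. Every module map $A_z\to A_z$ is invertible because $Q(1)\simeq*$.
\end{proof}

\subsection{A cosifted limit}

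Operadic $A$-modules in right $E_n$-modules are infinitesimal $E_n$-bimodules. We recall their description from \cite{AT}. For a finite set $S$, let $V_S$ be the disjoint union of open unit disks indexed by $S$ and of one copy of the complement of the closed unit disk in $\mathbb R^n$. An embedding is \emph{standard} if on each of these pieces it is a translation composed with a positive dilation. Let $\cF$ be the topological category of the $V_S$ and standard embeddings. Infinitesimal bimodules are presheaves on $\cF$, and $A$ is equivalent to the presheaf of standard embeddings into $\mathbb R^n$. Writing $\cD=\cF_{/A}$, we get
\begin{equation}\label{limit}
H(Q,z)\simeq\lim_{(V_S\to A)\in\cD^{\mathrm{op}}}Q(S).
\end{equation}
The next lemma is a variant of the siftedness of disk categories in \cite[\S5.5.2]{HA}.

\begin{lemm}\label{sifted}
The $\infty$-category $\cD$ is sifted.
\end{lemm}

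\begin{proof}
Let $\mathcal O$ be the poset of images of standard embeddings $V_S\to\mathbb R^n$. For any finite sets $S_1,\dots,S_m$, we claim that the map
\[\colim_{U\in\mathcal O}\prod_{i=1}^m\cF(V_{S_i},U)\to\prod_{i=1}^mA(V_{S_i})\]
is an equivalence. Evaluation at the centers of the disks identifies the factors with configuration spaces of $U$ and of $\mathbb R^n$, since the remaining choices form a convex set. The elements of $\mathcal O$ containing a given finite set form a cofiltered poset. The claim thus follows from \cite[Theorem A.3.1]{HA}.

Now take fibers of this map. The case $m=1$ shows that $\mathcal O\to\cD$ is cofinal. The case $m=2$ then shows that $\colim_{w\in\cD}\cD(x,w)\times\cD(y,w)$ is contractible for all $x,y$. As $\cD$ is nonempty, it is sifted.
\end{proof}

\begin{lemm}\label{finite}
If $Q$ is nilpotent, then $Z(Q)$ is $p$-finite.
\end{lemm}

\begin{proof}
We may assume that $Q=K_d(X)$. Put $K=B^{n+1}Q$. By Proposition \ref{deloop}, $Z(Q)\simeq H(K,0)$. Let $\cF_d\subset\cF$ be spanned by the $V_T$ with $|T|\le d$.

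An embedding of an object of $\cF_d$ into $V_S$ meets at most $d$ of the disks, so there is a least $V_T\subset V_S$ containing its image, and $|T|\le d$. Hence the restriction of $\cF(-,V_S)$ to $\cF_d$ is the homotopy colimit of the $\cF(-,V_T)$ for $T\subset S$ with $|T|\le d$. Since $K$ is a coskeleton, it follows that the presheaf $K$ is right Kan extended from $\cF_d$.

Thus $H(K,0)$ is a space of maps of presheaves on $\cF_d$. This category has finitely many isomorphism classes. Its mapping spaces and the values of $A$ are of finite type. The usual cosimplicial formula therefore presents $H(K,0)$ as the totalization of uniformly truncated $p$-finite spaces. Such a totalization is reached at a finite stage.
\end{proof}

\begin{prop}\label{high}
Let $Q$ be nilpotent, let $z\in Z(Q)$, and put $Y=\Omega_z^{n+1}Z(Q)$. For every connective $\FF_p$-algebra $R$, there is an equivalence of $E_n$-spaces under $Y$
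\[RY\simeq\Omega_z^{n+1}Z(RQ),\]
natural in $R$ and in $(Q,z)$.
\end{prop}

\begin{proof}
Identify $Y$ with $H(Q,z)$. Applying the lax monoidal functor $R(-)$ aritywise to the universal map of (D1) gives an $E_n$-map $RY\otimes A\to R(Y\otimes A)\to R(z^*A_z)$ under $A$. It is classified by an $E_n$-map $RY\to H(RQ,z)$. In terms of \eqref{limit}, this is the canonical map $R(\lim Q(S))\to\lim RQ(S)$.

The limit of the diagram \eqref{limit} in pro-$p$ spaces has materialization $Y$. Since $Y$ is $p$-finite by Lemma \ref{finite}, this limit is $Y$ itself by (P2). By (P1), $C^*Y$ is the colimit over $\cD$ of the $E_\infty$-algebras $C^*Q(S)$. By Lemma \ref{sifted}, this is also the colimit of the underlying complexes. We conclude by \eqref{dual} and Proposition \ref{deloop}.
\end{proof}

For a finite abelian $p$-group $\pi$, let $U(\pi)\subset k[\pi]^\times$ be the group of elements of augmentation $1$. For $R=k$, the proposition says that
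\begin{equation}\label{groups}
\pi_{n+1}Z(kQ)\cong U(\pi_0Y),\qquad \pi_{n+1+q}Z(kQ)\cong H_q(Y;k)\quad(q\ge1).
\end{equation}

\section{Cohomology of cobar constructions}

Given a map $Y'\to Y''$ with pointed target, its \emph{cobar construction} is the cosimplicial object $Y^\bullet=Y'\times(Y'')^\bullet$. Its totalization is the fiber of the map.

\begin{lemm}\label{vanishing}
If $Y'$ and $Y''$ are $p$-finite, then $H^a(H_q(Y^\bullet;k))=0$ for $a>q$.
\end{lemm}

\begin{proof}
This group is dual to the internal degree $q$ part of $\operatorname{Tor}_a^{H^*(Y'';k)}(H^*(Y';k),k)$. The algebra $H^*(Y'';k)$ is a finite product of connected algebras, and we may replace it by the factor corresponding to the base point. The $a$-th term of the normalized bar complex then lies in degrees at least $a$.
\end{proof}

Let $W$ be a Cohen ring of $k$, with a lift $\sigma$ of the Frobenius. For a finite abelian $p$-group $\pi$, let $I=I(\pi)\subset W[\pi]$ be the augmentation ideal. Let $\Phi$ be the endomorphism $\sum w_gg\mapsto\sum\sigma(w_g)g^p$ of $W[\pi]$. For $u\in1+I$ we have $u^p/\Phi(u)\in1+pI$, so there is a natural homomorphism
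\[\Gamma:1+I\to I,\qquad \Gamma(u)=\tfrac1p\log\big(u^p/\Phi(u)\big).\]
This is the integral logarithm. The next lemma is the version, for a separably closed residue field, of the exact sequence in \cite[Chapter 6]{Oli}.

\begin{lemm}\label{log}
The sequence $1\to\pi\to1+I\xrightarrow{\Gamma}I\to0$ is exact.
\end{lemm}

\begin{proof}
Choose generators $g_i$ of $\pi$. Consider the surjection $W[[x_1,\dots,x_m]]\to W[\pi]$ sending $1+x_i$ to $g_i$. Both $\Phi$ and $\Gamma$ lift to the power series ring, with $\Phi(x_i)=(1+x_i)^p-1$, and there $\Gamma=(1-\Phi/p)\log$. If $y$ has order at least $r\geq1$, it follows that $\Gamma(1+y)\equiv y-p^{r-1}\sigma(y)$ modulo terms of degree greater than $r$, where $\sigma$ acts on the coefficients. Thus $\Gamma(1+I^r)\subset I^r$, and $\Gamma$ induces $1-p^{r-1}\sigma$ on $I^r/I^{r+1}$.

The group $I^r/I^{r+1}$ is killed by a power of $p$, so this map is bijective for $r\ge2$. On $I/I^2=W\otimes\pi$ it is $1-\sigma$, which is surjective with kernel $\pi$ because $k$ is separably closed. The $I$-adic and $p$-adic topologies of $I$ agree, so the filtration is complete. Since $\Gamma$ vanishes on $\pi$, the lemma follows.
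\end{proof}

\begin{prop}\label{units}
Let $\pi^\bullet$ be the cobar construction of a homomorphism $\phi:\pi'\to\pi''$ of finite abelian $p$-groups. Then $H^a(\pi^\bullet)\to H^a(U(\pi^\bullet))$ is an isomorphism for $a\ge1$.
\end{prop}

For $\pi'=0$, this is a known computation of Sweedler cohomology; see \cite{EG}.

\begin{proof}
Put $I^\bullet=I(\pi^\bullet)$. The complex $I^\bullet/p$ is a summand of $k[\pi^\bullet]$, so it is acyclic in positive degrees by Lemma \ref{vanishing}. The same is then true of $I^\bullet$ and of $1+pI^\bullet$, which have complete filtrations with graded pieces $I^\bullet/p$. Consequently $H^a(1+I^\bullet)\cong H^a(U(\pi^\bullet))$ for $a\ge1$.

We have $H^0(W[\pi^\bullet])=W[\ker\phi]$. So $H^0(\Gamma)$ is the map $\Gamma$ for the group $\ker\phi$, which is surjective. The long exact sequence of Lemma \ref{log} now gives $H^a(\pi^\bullet)\cong H^a(1+I^\bullet)$ for $a\ge1$.
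\end{proof}

\section{Main theorem over a separably closed field}

In preparation for Galois descent, we carry along a profinite set $J=\lim J_i$. For a space, group or ring $X$, write $X_J=\colim X^{J_i}$. On spaces, this functor preserves finite limits and truncations. On abelian groups it is exact. The unit $Q\to\FF_pQ$ induces maps $Z(Q)_J\to Z((\FF_p)_JQ)\to Z(k_JQ)$, and hence a map
\[\alpha_Q:\tn Z(Q)_J\to\tn Z(k_JQ).\]

\begin{prop}\label{step}
Let $Q'\to K$ be a map from a nilpotent operad to an Eilenberg-MacLane operad, with fiber $Q$ and cobar construction $Q^\bullet$. Then $\alpha_Q$ is a base change of $\Tot\alpha_{Q^\bullet}$.
\end{prop}

\begin{proof}
Put $Z^\bullet=Z(Q^\bullet)_J$ and $F^\bullet=Z(k_JQ^\bullet)$. The first is the cobar construction of $Z(Q')_J\to Z(K)_J$, so its totalization is $Z(Q)_J$. By (P1) and \eqref{dual} we have $k_JQ\simeq\Tot k_JQ^\bullet$, so $\Tot F^\bullet\simeq Z(k_JQ)$. We must show that the square
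\[\xymatrix{
\tn\Tot Z^\bullet\ar[r]\ar[d]&\tn\Tot F^\bullet\ar[d]\\
\Tot\tn Z^\bullet\ar[r]&\Tot\tn F^\bullet}\]
is cartesian.

Since $\tn$ preserves products, the lower left corner is the fiber of $\tn Z(Q')_J\to\tn Z(K)_J$. As $n\ge1$, each of its components contains the image of some $z\in Z(Q)_J$. After cutting $J$ into finitely many open subsets, we may assume that $z\in Z(Q)$. This point makes $Z^\bullet$ and $F^\bullet$ pointed. The map between the vertical fibers is
\begin{equation}\label{fibers}
\tn\Tot(\tau_{>n}Z^\bullet)\to\tn\Tot(\tau_{>n}F^\bullet),
\end{equation}
where $\tau_{>n}$ denotes the $n$-connected cover.

Let $Y^\bullet=\Omega_z^{n+1}Z(Q^\bullet)$. It is the cobar construction of a map of $p$-finite spaces. For $q\ge1$, \eqref{groups} and its version over $k_J$ give
\[\pi_{n+1+q}Z^\bullet=(\pi_qY^\bullet)_J,\qquad \pi_{n+1+q}F^\bullet=H_q(Y^\bullet;k)_J.\]
The first has normalized complex concentrated in degrees $0$ and $1$. The second has no cohomology above degree $q$, by Lemma \ref{vanishing}. So Lemma \ref{tot}(1) applies to both sides of \eqref{fibers}. The map on $\pi_i$, for $0\le i\le n$, is
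\[H^{n+1-i}(\pi_0Y^\bullet)_J\to H^{n+1-i}(U(\pi_0Y^\bullet))_J.\]
It is an isomorphism by Proposition \ref{units}.
\end{proof}

\begin{theo}\label{closed}
For every nilpotent operad $Q$, the map $\alpha_Q$ is an equivalence.
\end{theo}

\begin{proof}
We begin with Eilenberg-MacLane operads. We show by descending induction on $m$ that $\alpha_K$ has $m$-truncated fibers for all such $K$ at once. This is clear for $m=n$, and the case $m=-2$ is our claim.

Assume the statement for some $m\ge-1$, and apply Proposition \ref{step} to $*\to BK$. A fiber of $\alpha_K$ is then of the form $\Tot X^\bullet$, where $X^s$ is a fiber of $\alpha_{(BK)^s}$. Thus $X^s$ is $m$-truncated and $X^0$ is contractible. Compute the totalization using only the cofaces. For $s\ge1$, the $s$-th map of the resulting tower is a base change of $X^s\to\Map(S^{s-1},X^s)$, whose fibers are $(m-1)$-truncated. So $\Tot X^\bullet$ is $(m-1)$-truncated, which completes the induction.

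Now consider the class of nilpotent $Q$ such that $\alpha_{Q\times K}$ is an equivalence for all Eilenberg-MacLane operads $K$. We have just shown that it contains $*$. It is closed under equivalences and retracts. Suppose that it contains $Q'$ and that $Q$ is the fiber of a map from $Q'$ to an Eilenberg-MacLane operad $K'$. Then $Q\times K$ is the fiber of $Q'\times K\to K'$, whose cobar construction has terms $Q'\times K\times(K')^s$. By Proposition \ref{step}, the class contains $Q$. Hence it contains all nilpotent operads.
\end{proof}

\begin{rem}\label{sharp}
On $\pi_{n+1}$, the map $Z(Q)\to Z(kQ)$ is the inclusion $\pi\subset U(\pi)$, where $\pi=\pi_{n+1}Z(Q)$. The group $U(\pi)$ is infinite unless $\pi=0$. For $Q=K_2(B^{n+1}\FF_p)$ we have $\pi=\FF_p$. So $\tn$ cannot be replaced by $\tau_{\le n+1}$ in Theorem \ref{main}.
\end{rem}

\section{General coefficients}

\subsection{Galois descent}

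\begin{prop}\label{galois}
Let $Q$ be nilpotent and put $T=\tn Z(Q)$. There is a natural map $Z(\kappa Q)\to\Map(BG,T)$ with $n$-connected fibers. Let $t\in\Map(BG,T)$, let $z\in Z(Q)$ lift its value at the base point, and put $Y=\Omega^{n+1}_zZ(Q)$. Then $\pi_{n+1+q}$ of the fiber over $t$ is $U(\pi_0Y)^G$ for $q=0$, and $H_q(Y;k)^G$ for $q\ge1$, for a semilinear action of $G$ on $H_*(Y;k)$.
\end{prop}

\begin{proof}
The Amitsur complex of $\kappa\to k$ is $k_{G^\bullet}$. By \eqref{dual}, $Z(\kappa Q)$ is therefore the totalization of $F^\bullet=Z(k_{G^\bullet}Q)$. The inclusion $(\FF_p)_{G^\bullet}\to k_{G^\bullet}$ is cosimplicial, so Theorem \ref{closed} gives a cosimplicial equivalence $\tn F^\bullet\simeq T_{G^\bullet}$. As $T$ is truncated, $\Tot T_{G^\bullet}=\Map(BG,T)$. This defines the map.

Its fiber over $t$ is $\Tot X^\bullet$, where $X^\bullet$ is the fiber of $F^\bullet\to\tn F^\bullet$. The vertex $[0]\to[s]$ that induces the inclusion of constants $k\to k_{G^s}$ identifies the $s$-th component of $t$ with the image of $z$. Put $N_0=U(\pi_0Y)$ and $N_q=H_q(Y;k)$ for $q\ge1$. Proposition \ref{high} gives $\pi_{n+1+q}X^s=(N_q)_{G^s}$. By naturality, $\pi_{n+1+q}X^\bullet$ is the complex of continuous cochains of $G$ with values in $N_q$. Here $G$ acts on $k$ in the usual way, and on $\pi_0Y$ and $H_q(Y;\FF_p)$ through $t_*:G\to\pi_1T=\pi_1Z(Q)$.

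A $k$-vector space with a continuous semilinear action has no higher cohomology, by the additive form of Hilbert's Theorem 90. This applies to $N_q$ for $q\ge1$. It also applies to the graded pieces of the finite filtration of $N_0$ by powers of the augmentation ideal. We conclude by Lemma \ref{tot}(2).
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Take the tower $\{Q_s\}$ of Corollary \ref{tower} and put $Z_s=Z(Q_s)$. These spaces are $p$-finite by Lemma \ref{finite}. In particular, $\tn\lim Z_s\simeq\lim\tn Z_s$. For $z\in\lim Z_s$, write $Y_s=\Omega_z^{n+1}Z_s$. If $\lim Z_s$ is $n$-truncated, then the pro-space $\{Y_s\}$ is contractible by (P2). We refer to this as the truncated case. By Lemma \ref{linear}, the space to be computed is $Z(RQ)$.

Suppose first that $R=\kappa$. Proposition \ref{galois} gives a map
\[Z(\kappa Q)=\lim_sZ(\kappa Q_s)\to\lim_s\Map(BG,\tn Z_s).\]
Each fiber is the limit of a tower of $n$-connected spaces. By the same proposition, their homotopy groups form towers of finite dimensional affine spaces over $\kappa$, with affine transition maps. Such towers satisfy the Mittag-Leffler condition. So the fibers are $n$-connected, and they are contractible in the truncated case. This proves the theorem for fields.

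Next, let $V$ be a finite dimensional $\kappa$-vector space and let $f\in Z(\kappa Q)$. For $j\ge0$, let $D_j$ be the fiber over $f$ of the map $Z((\kappa\oplus V[j])Q)\to Z(\kappa Q)$. We claim that $D_j$ is $(n+j)$-connected, and contractible in the truncated case.

The module $V$ is a retract of $k\otimes_\kappa V$, and $R\mapsto Z(RQ)$ preserves pullbacks. Hence $D_j$ is a retract of the corresponding fiber over $k$, and we may assume that $\kappa=k$. By the case of fields, $f$ then comes from some $z\in\lim Z_s$. We have $D_j\simeq\Omega^{n+1}D_{j+n+1}$, so Proposition \ref{high} gives
\[\pi_iD_j\cong\lim_s\widetilde H_{i-j-n-1}(Y_s;V).\]
There is no $\lim^1$ term because these vector spaces are finite dimensional. The claim follows.

Call a map of rings $R'\to R''$ \emph{elementary} if it is a base change of $\kappa\to\kappa\oplus V[j]$ with $j\ge1$. The fibers of $Z(R'Q)\to Z(R''Q)$ are then path spaces in some $D_j$. So they are $n$-connected, and contractible in the truncated case.

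A complete local ring $R$ is obtained from $\kappa$ by elementary maps and limits of towers. Indeed, one filters $\pi_0R$ by the powers of the maximal ideal, and one filters in the same way the module $\pi_jR$ in each square-zero extension $\tau_{\le j}R\to\tau_{\le j-1}R$; see \cite[\S7.4.1]{HA}. The functor $R\mapsto Z(RQ)$ preserves the limits of these towers of connective rings, since the spaces $Q(r)$ are of finite type. Therefore $Z(RQ)\to Z(\kappa Q)$ has $n$-connected fibers, and it is an equivalence in the truncated case.\qed

\section{Stable automorphisms}

\subsection{Proof of Theorem \ref{mainn}}

Put $\mathcal A=\Aut(\h E_n)$ and $\mathcal A_R=\Aut_1(R[E_n])$. By Lemma \ref{linear}, it suffices to compute $\pi_0\mathcal A_R$. Let $T_s=\tn Z_s$, where $\{Z_s\}$ is the tower for $Q=E_n$. It gives $\pi_1\mathcal A$ its profinite topology.

The continuous chains functor $\{X_i\}\mapsto\lim\kappa[X_i]$ is lax symmetric monoidal and takes $\h E_n$ to $\kappa[E_n]$. Together with base change, it gives maps of monoids
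\[\mathcal A\to\mathcal A_\kappa\to\mathcal A_k,\qquad\mathcal A_R\to\mathcal A_\kappa.\]
These are the restrictions to invertible components of the maps studied above. So $\mathcal A\to\mathcal A_k$ and $\mathcal A_R\to\mathcal A_\kappa$ are equivalences after applying $\tn$. It follows that $\tn\mathcal A_\kappa\to\tn\mathcal A_k$ has a multiplicative section. By Theorem \ref{main}, its fiber is $\mathcal N=\lim_s\Map_*(BG,T_s)$. Thus
\[\pi_0\mathcal A_R\cong\pi_0\mathcal N\rtimes\pi_0\mathcal A.\]

The group $G$ has $p$-cohomological dimension at most $1$ \cite[II.2.2]{Ser}. Obstruction theory therefore gives
\begin{equation}\label{obstruction}
\pi_0\Map_*(BG,T_s)=\Hom(G,\pi_1T_s),\qquad\pi_i\Map_*(BG,T_s)=\mathrm{Der}(G,\pi_{i+1}T_s)
\end{equation}
for $i\ge1$, where $\mathrm{Der}$ denotes continuous $1$-cocycles. For the same reason, $\mathrm{Der}(G,-)$ is exact on finite $p$-primary modules. So these towers satisfy the Mittag-Leffler condition, and $\pi_0\mathcal N$ is in bijection with $\Hom(G,\pi_1\mathcal A)$.

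Explicitly, let $f\in\mathcal A_\kappa$, and let $\gamma$ be a path from the identity to $f$ in $\mathcal A_k$. The associated homomorphism sends $g\in G$ to the loop formed by $g(\gamma)$ and the reverse of $\gamma$. The group $G$ acts on $\mathcal A_k$ by monoid maps under $\mathcal A$. Hence the bijection is a group isomorphism, equivariant for conjugation by $\pi_0\mathcal A$.\qed

\subsection{Proof of Theorem \ref{main2} and Corollary \ref{sphere}}

Let $n=2$. The map $E_2(r)\to E_2(r-1)$ has homotopy fiber a finite wedge of circles, with trivial monodromy on homology. Bousfield-Kan completion preserves such fiber sequences \cite[II.5.1]{BK} and sends a finite wedge of circles to an aspherical space \cite[IV.5.3]{BK}. So the materialization of $\h E_2$ is aritywise $1$-truncated, and $\Map(\h E_2,\h E_2)$ is $1$-truncated.

By the last assertion of Theorem \ref{main}, $\mathcal A_R$ is $2$-truncated. For $i\ge2$, the tower of finite groups $\{\pi_iT_s\}$ has trivial limit, so it is pro-trivial. By \eqref{obstruction}, $\mathcal N$ is discrete. Thus $\pi_i\mathcal A_R\cong\pi_i\mathcal A$ for all $i\ge1$, and these groups vanish for $i\ge2$.

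An element of $\pi_1\mathcal A$ is determined by the natural automorphisms that it induces on the fundamental groupoids in each arity. These are compatible with operadic composition. Each $E_2(r)$ with $r\ge2$ is connected and contains a composite of binary operations. Hence the continuous homomorphism $\pi_1\mathcal A\to\pi_1\h E_2(2)=\ZZ_p$ is injective. Its image is closed, and it contains a generator because of the action of $\mathrm{SO}(2)$ on $E_2$. So $\pi_1\mathcal A\cong\ZZ_p$.

By Theorem \ref{horel}, $\pi_0\mathcal A\cong\pgt$, and this group acts on $\ZZ_p$ through $\chi$. Theorem \ref{main2} now follows from Lemma \ref{linear} and the computation of $\pi_0\mathcal A_R$ above.

Finally, the spaces $E_2(r)$ are finite complexes up to homotopy, so $L_p\Sigma^\infty_+E_2\simeq\mathbb S_p[E_2]$. Perfect $\mathbb S_p$-modules form a full symmetric monoidal subcategory of $p$-complete spectra. Corollary \ref{sphere} is thus the case $R=\mathbb S_p$, for which $G=\h\ZZ$.\qed

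\begin{rem}
For $n\ge2$, the same results hold for the operad $E_n^{>0}$ without nullary operation. By \cite[Theorem 5.4.4.5]{HA} (see also \cite{HKK}), restriction identifies $\Map(R[E_n],R[E_n])$ with the components of $\Map(R[E_n^{>0}],R[E_n])$ whose product admits a unit up to homotopy. An automorphism of $R[E_n^{>0}]$ multiplies the product by some $\lambda\in(\pi_0R)^\times$, and $\lambda^{-1}$ is then such a unit. Hence $\Aut(R[E_n])\simeq\Aut(R[E_n^{>0}])$.
\end{rem}

\end{document}
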